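\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thmMain}{Theorem \ref{thm:main}}
\newtheorem*{thmThree}{Theorem \ref{thm:three}}
\newtheorem*{thmTwo}{Theorem \ref{thm:two}}
\newtheorem*{thmEquiv}{Theorem \ref{thm:equiv}}
\newtheorem*{thmFirst}{Theorem \ref{thm:first}}
\newtheorem*{thmSecond}{Theorem \ref{thm:second}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\CP{\C P}
\def\cO{\mathcal O}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cT{\mathcal T}
\def\Dinv{D_{\mathrm{inv}}}
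\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Bk}{Bk}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\title[Rational cuspidal curves]{Foliations and the classification of rational cuspidal curves with at least two cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We use holomorphic foliations to prove Palka's Negativity Conjecture for all rational cuspidal plane curves with at least two singular points. By the work of Palka and Pe\l ka, this completes the classification of such curves up to projective equivalence. It also proves the Flenner--Zaidenberg rigidity conjecture for these curves, Piontkowski's conjecture on curves with three or more cusps, and the Bodn\'ar--N\'emethi conjecture.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
A rational cuspidal curve $C\subset\CP^2$ is the image of an injective morphism $\CP^1\to\CP^2$. The central question about these curves is to list them all. The answer is known if $\CP^2\setminus C$ is not of log general type; see \cite[Lemma 2.14]{PP1}. Such a curve has at most two cusps \cite{Wak}. In the remaining case several infinite series have been found, and the difficulty is to show that there are no other curves.

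One line of attack is topological. Borodzik and Livingston \cite{BL} used Heegaard Floer homology to restrict the semigroups of the cusps. Borodzik and Hom \cite{BH} used its involutive version to obtain further restrictions on curves of odd degree with at least two cusps. These obstructions are strong, but they leave some configurations undecided already in degree $7$.

The other line is algebraic. Let $(X,D)\to(\CP^2,C)$ be the minimal log resolution and suppose that $X\setminus D$ is of log general type. Flenner and Zaidenberg \cite{FZ1,FZ2} conjectured that $\cT_X(-\log D)$ has no cohomology. The weak form of their \emph{rigidity conjecture} says that the Euler characteristic of this sheaf, which equals $K_X\cdot(K_X+D)$, is zero. Palka \cite[Conjecture 4.7]{Pal} proposed the \emph{Negativity Conjecture}, $\kappa(K_X+\frac12D)=-\infty$. Using the minimal model program for $(X,\frac12D)$, Koras and Palka proved the Coolidge--Nagata conjecture \cite{KP1} and showed that only one curve has more than three cusps \cite{KP2}. Palka and Pe\l ka \cite{PP1,PP2} classified the curves that satisfy the Negativity Conjecture. As is pointed out in \cite{KP2}, what is left of the classification problem is to prove this conjecture for curves with at most three cusps.

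Curves with three cusps have been classified under restrictions on the highest multiplicity \cite{FZ2,FZ3,Fen}. Piontkowski \cite{Pio} conjectured, on the basis of a computer search, that the known curves with three or more cusps are the only ones.

\subsection{Main results}
We prove the Negativity Conjecture whenever there is more than one cusp.

\begin{thmMain}
Let $C\subset\CP^2$ be a rational cuspidal curve with at least two cusps. Then $\kappa(K_X+\frac12D)=-\infty$.
\end{thmMain}

For these curves the lists of Palka and Pe\l ka are therefore complete. We describe a cusp by its multiplicity sequence, omit the final $1$'s, and write $m_k$ for $m$ repeated $k$ times.

\begin{thmThree}
The rational cuspidal curves with at least three cusps are those in the following table. Each entry determines exactly one curve up to projective equivalence.
\begin{center}
\begin{tabular}{|c|l|l|}\hline
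Degree & Cusps & Parameters\\\hline
$a+b+2$ & $(a+b),\ (2_a),\ (2_b)$ & $a\ge b\ge1$\\\hline
$2k+3$ & $(2k,2_k),\ (3_k),\ (2)$ & $k\ge2$\\\hline
$3k+4$ & $(3k,3_k),\ (4_k,2,2),\ (2)$ & $k\ge2$\\\hline
$5$ & $(2,2),\ (2,2),\ (2,2)$ & \\\hline
$5$ & $(2,2,2),\ (2),\ (2),\ (2)$ & \\\hline
\end{tabular}
\end{center}
\end{thmThree}

\begin{thmTwo}
The rational cuspidal curves with two cusps and complement of log general type are the curves of the ten types $\mathcal A,\dots,\mathcal J$ of \cite{PP1,PP2}.
\end{thmTwo}

These types consist of four series with three parameters, five series with one parameter, and one curve of degree $14$. The rigidity conjecture for curves with at least two cusps follows (Corollary~\ref{cor:rigid}), and so does the conjecture of Bodn\'ar and N\'emethi \cite{BN}, for any number of cusps (Corollary~\ref{cor:BN}). We do not appeal to \cite{KP2}, so we also obtain a new proof that there are at most four cusps.

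One step of the proof is valid for any number of cusps. It shows that the Negativity Conjecture is no stronger than weak rigidity.

\begin{thmEquiv}
Let $C$ be a rational cuspidal curve with complement of log general type. Then $\kappa(K_X+\frac12D)=-\infty$ if and only if $K_X\cdot(K_X+D)=0$.
\end{thmEquiv}

\begin{remark}
We do not prove the Negativity Conjecture for curves with exactly one cusp; see Section~\ref{sec:onecusp}.
\end{remark}

\subsection{Outline of the proof}
Theorem~\ref{thm:equiv} is proved in Section~\ref{sec:log}, by a version of Palka's construction of almost minimal models \cite{Pal}. It remains to exclude $K_X\cdot(K_X+D)>0$.

If this number is positive, the Riemann--Roch theorem gives a logarithmic $1$--form with values in the canonical bundle. We regard it as a foliation, whose logarithmic conormal class $N$ is at least $-K$. The complement of $C$ has Euler characteristic $1$, and this bounds $K\cdot L$ from below, where $L$ is the logarithmic canonical class of the foliation. The main observation is that this bound is just what Riemann--Roch needs in order to produce another foliation, with conormal class at least $N-K$. Each cusp adds one to the relevant Euler characteristic. The process cannot go on forever, and in Section~\ref{sec:fol} we determine how it can stop.

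With three or more cusps it cannot stop at all. With two cusps there are two borderline situations. In both, the Baum--Bott formula gives an exact relation between the resolution graphs of the cusps. We show in Sections~\ref{sec:first} and~\ref{sec:second} that neither situation occurs.

Throughout, we work over $\C$. A divisor class is called \emph{effective} if it has a nonzero section.

\section{Log resolutions and the divisor $2K+D$}\label{sec:log}
\subsection{Cusps and their resolutions}\label{sec:cusps}
Let $C$ be a rational cuspidal curve of degree $d$ with cusps $z_1,\dots,z_c$, $c\ge1$, and let $U=\CP^2\setminus C$. The divisor $D$ is a tree of smooth rational curves. We write $D=C'+Q_1+\dots+Q_c$, where $C'$ is the strict transform of $C$ and $Q_j$ lies over $z_j$. Let $H$ be the pull-back of a line, and set
\[K=K_X,\qquad G=2K+D,\qquad p=K\cdot(K+D),\qquad \gamma=-C'^2.\]

For a subcurve $\Pi$ of a reduced divisor $D$ put $\beta(\Pi)=\Pi\cdot(D-\Pi)$, and let $\disc\Pi$ be the determinant of minus its intersection matrix. A \emph{twig} is a chain $\Gamma_1,\dots,\Gamma_s$ of smooth rational components with $\beta(\Gamma_1)=1$ and $\beta(\Gamma_i)=2$ for $i>1$. The curve $\Gamma_1$ is a \emph{tip}. A chain with self-intersections $-b_1,\dots,-b_s$ is denoted by $[b_1,\dots,b_s]$.

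A cusp is resolved by blowing up infinitely near points $x_1,\dots,x_n$, at which the strict transforms of $C$ have multiplicities $m_1,\dots,m_n$. A point $x_i$ is a \emph{satellite} if it lies on two exceptional curves. The following facts are standard.
\begin{itemize}
\item The class $H$ and the components of the $Q_j$ form a basis of $\Pic X$. The divisor $D$ is big, and its components form a basis of $\Pic X\otimes\Q$.
\item The last exceptional curve $R_j$ is the only $(-1)$--curve in $Q_j$. It meets $C'$, and $\beta(R_j)=3$. We set $R=R_1+\dots+R_c$.
\item The last but one exceptional curve $T_j$ is a $(-2)$--curve. It meets $R_j$, and $\beta(T_j)\le2$.
\item The two connected components of $Q_j-R_j$ have coprime discriminants, both greater than $1$. Their product is $v_j=\sum m_i^2$. In particular
\begin{equation}\label{eq:dsquare}
d^2=v_1+\dots+v_c-\gamma .
\end{equation}
\end{itemize}

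\subsection{Complements of log general type}
Except in Sections~\ref{sec:curves} and~\ref{sec:examples}, we assume from now on that $U$ is of log general type, that is, $K+D$ is big. We use the following results.
\begin{itemize}
\item[(F1)] $U$ contains no curve isomorphic to $\C$; see \cite{MT}.
\item[(F2)] $H^0(\cT_X(-\log D))=0$, because $U$ has finitely many automorphisms \cite[Chapter~11]{Iit}.
\item[(F3)] $h^0(G)=\chi(G)=p$; see \cite[Section 4]{Pal}. Indeed, by (F1) the negative part of $K+D$ is supported on twigs and has coefficients less than $1$, so the Kawamata--Viehweg vanishing theorem applies.
\item[(F4)] No invertible subsheaf of $\Omega^1_X(\log D)$ is big. This is the Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV}.
\item[(F5)] Every torsion-free quotient of $\Omega^1_X(\log D)$ has pseudoeffective determinant \cite{CP}.
\end{itemize}

\begin{remark}\label{rem:negdef}
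Suppose that a pseudoeffective divisor is written as $P+B$, where $B$ is supported on a negative definite curve $\Delta$ and $P$ is orthogonal to the components of $\Delta$. If $P\cdot\Gamma<0$ for an irreducible curve $\Gamma$, then $\Gamma+\Delta$ is negative definite. This is because the image of $P$ on the surface obtained by contracting $\Delta$ is pseudoeffective.
\end{remark}

\subsection{Contracting $(-1)$--curves}\label{sec:contract}
We call $D$ and its images the \emph{boundary}. For a $(-1)$--curve $A$, let $e(A)$ be its intersection number with the boundary. Thus $e(R_j)=2$. Contract $R_1,\dots,R_c$, and go on contracting $(-1)$--curves with $e(A)\le2$, one at a time, until none is left. Denote the result by $\psi\colon(X,D)\to(V,D_V)$.

\begin{lemma}\label{lem:contract}
At each step, either $A$ lies in the boundary and $e(A)\in\{1,2\}$, or $A$ meets the boundary transversally at two smooth points. The image of $A$ is a singular point of the new boundary, of multiplicity $2$ if $e(A)=1$. The twigs of $D_V$ consist of components of the $Q_j$, and $\psi$ is an isomorphism near them.
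\end{lemma}
\begin{proof}
After $R$ is contracted, the twigs of the boundary avoid the resulting triple points, so they have the stated property. Suppose that they have it at some stage. Then no twig contains a $(-1)$--curve. If $A$ lies in the boundary, it follows that $\beta(A)\ge2$, and $e(A)=\beta(A)-1$. If it does not, it meets the boundary in at least two points, by (F1) and because $U$ is affine.

Suppose that a twig of the new boundary passes through the image of $A$. This image is then a node which disconnects the new boundary. The old boundary is connected, so $A$ lies in it, and in fact in one of its twigs. This is impossible, so the property of twigs persists.
\end{proof}

In one step $2K+D$ exceeds the pull-back of its image by $(2-e(A))A$, and $K+D$ exceeds the pull-back of its image by $(1-e(A))A$. Let $g\ge c$ be the number of steps with $e(A)=2$. Let $Z_0$ be the sum of the total transforms on $X$ of the contracted curves with $e(A)=1$. For $G_V=2K_V+D_V$ we obtain
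\begin{equation}\label{eq:onV}
\begin{gathered}
G=\psi^*G_V+Z_0,\qquad \chi(G_V)=p,\qquad p_a(D_V)=g,\\
K_V\cdot G_V=K_V^2+p-g,\qquad (K_V+D_V)\cdot G_V=2p-2.
\end{gathered}
\end{equation}
Let $\Delta$ be the union of the twigs of $D_V$ that consist of $(-2)$--curves. On each connected component $\Gamma_1,\dots,\Gamma_s$ of $\Delta$ take the divisor $\sum_i\frac{s+1-i}{s+1}\Gamma_i$, and let $\Bk\Delta$ be the sum of these divisors. Then $G^+=G_V-\Bk\Delta$ is orthogonal to the components of $\Delta$.

\begin{proposition}\label{prop:G}
Suppose that $G$ is pseudoeffective.
\begin{itemize}
\item[(a)] $G^+$ is nef. Hence the negative part of the Zariski decomposition of $G$ is $\Bk\Delta+Z_0$.
\item[(b)] $p\ge1$.
\item[(c)] If $p=1$ and $G^+$ is neither big nor numerically trivial, then $K_V\cdot G^+=-1$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) Suppose that $G^+\cdot\Gamma<0$. By Remark~\ref{rem:negdef} the curve $\Gamma+\Delta$ is negative definite. If $\Gamma$ is a $(-1)$--curve, this forces $\Gamma\cdot\Delta\le1$. Then $\Bk\Delta\cdot\Gamma<1\le G_V\cdot\Gamma$, a contradiction. So $K_V\cdot\Gamma\ge0$, and therefore $\Gamma\subset D_V$.

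Let $\Gamma$ meet $t$ connected components of $\Delta$. Then
\[G^+\cdot\Gamma\ge K_V\cdot\Gamma+2p_a(\Gamma)-2+\beta(\Gamma)-t/2 .\]
As $t\le\beta(\Gamma)$, we get $p_a(\Gamma)=0$. Then $t<\beta(\Gamma)$, because $p_a(D_V)>0$. The right hand side can be negative only if $K_V\cdot\Gamma=0$ and $(\beta(\Gamma),t)$ is $(1,0)$ or $(2,1)$. But then $\Gamma\subset\Delta$, a contradiction.

For (b) and (c) we distinguish three cases. Note that the components of $\Delta$ are part of a basis of $\Pic X$, by Lemma~\ref{lem:contract}.

Suppose that $G^+$ is big and $p=0$. Kawamata--Viehweg vanishing gives $0\le\chi(K_V+G_V)=K_V\cdot G_V=K_V\cdot G^+$. By \eqref{eq:onV} we have $K_V^2\ge g\ge1$, so $h^0(-K_V)\ge2$. Since $G^+$ is nef and big, this implies $K_V\cdot G^+<0$, a contradiction.

Suppose that $G^+\equiv0$. Then the class of $\Bk\Delta$ is integral, so $\Delta$ is empty. By \eqref{eq:onV}, $p=1$.

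Finally, suppose that $G^+\not\equiv0$ and $(G^+)^2=0$. Then $K_V\cdot G^+=-(K_V+D_V)\cdot G^+<0$. By Riemann--Roch, $G^+\equiv\lambda F$ with $\lambda>0$, where $F$ is a fiber of a $\CP^1$--fibration. A $(-1)$--curve $A$ in a fiber has $\Bk\Delta\cdot A=G_V\cdot A\ge1$, so it meets two components of $\Delta$. Thus every singular fiber is a chain $[2,1,2]$ with both ends in $\Delta$. The sum of the ends of two such fibers would be divisible by $2$ in $\Pic X$. Hence the number $\sigma$ of singular fibers is at most $1$. As $\Delta$ lies in fibers, \eqref{eq:onV} gives
\[0<2\lambda=-K_V\cdot G^+=(K_V+D_V)\cdot G^+=2p-2+\sigma .\]
So $p\ge1$, and $K_V\cdot G^+=-1$ if $p=1$.
\end{proof}

\begin{theorem}\label{thm:equiv}
Let $C$ be a rational cuspidal curve with complement of log general type. Then $\kappa(K_X+\frac12D)=-\infty$ if and only if $K_X\cdot(K_X+D)=0$.
\end{theorem}
\begin{proof}
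Combine (F3) with Proposition~\ref{prop:G}(b).
\end{proof}

\section{Logarithmic foliations}\label{sec:fol}
In this section, and in Sections~\ref{sec:first} and~\ref{sec:second}, we assume that
\[c\ge2\qquad\text{and}\qquad p\ge1 .\]
Our aim is to reach a contradiction. A member of $|G|$ has degree $G\cdot H=d-6$, so it does not contain $C'$. Hence $\gamma+c-4=G\cdot C'\ge0$. In particular $\gamma>0$ if $c\le3$.

\subsection{Residues and index formulas}
A foliation $\cF$ on $X$ is given by a saturated invertible subsheaf $\cO(N_X)\subset\Omega^1_X(\log D)$, that is, by a section $\omega$ of $\Omega^1_X(\log D)(-N_X)$ with isolated zeros. Set $L_X=K+D-N_X$. By (F4) and (F5), $N_X$ is not big and $L_X$ is pseudoeffective.

A component $\Gamma$ of $D$ is invariant if and only if the residue of $\omega$ along $\Gamma$, which is a section of $\cO_\Gamma(-N_X)$, is not zero. Let $\Dinv$ be the sum of the invariant components. We call its connected components \emph{blocks}. For a connected curve $\Pi\subset\Dinv$ put $l(\Pi)=-N_X\cdot\Pi$. This is the number of zeros of the residues on $\Pi$, and
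\begin{equation}\label{eq:Lblock}
L_X\cdot\Pi=\beta(\Pi)-2+l(\Pi).
\end{equation}

The normal and canonical classes of $\cF$ in the usual sense are $N_\cF=\Dinv-N_X$ and $K_\cF=L_X-(D-\Dinv)$. We need three classical formulas; see \cite[Chapters 2 and 3]{Br1}.
\begin{itemize}
\item \emph{Tangency.} If an irreducible curve $\Gamma$ is not invariant, then $(K_\cF+\Gamma)\cdot\Gamma\ge0$. This also holds on surfaces with cyclic quotient singularities \cite{Br2}. In particular $(L_X+\Gamma)\cdot\Gamma\ge0$ if $\Gamma\not\subset D$, and $L_X\cdot\Gamma\ge0$ if $\Gamma\subset D$.
\item \emph{Camacho--Sad.} The self-intersection of a smooth invariant curve is the sum of its indices at the singular points of $\cF$. If $\omega=f_1\,dx/x+f_2\,dy/y$ and $f_1(0)\neq0$, the index of $\{x=0\}$ at the origin is $-f_2(0)/f_1(0)$.
\item \emph{Baum--Bott.} If all singular points are nondegenerate, then $N_\cF^2$ is the sum over these points of $2+\lambda+\lambda^{-1}$, where $\lambda$ is the ratio of the eigenvalues.
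\end{itemize}

\begin{lemma}\label{lem:residue}
Let $\Pi\subset\Dinv$ be connected and negative definite. Suppose that wherever $\Pi$ meets another component of $D$, the residue along that other component vanishes. Then $l(\Pi)\ge1$. In particular this holds for every negative definite block.
\end{lemma}
\begin{proof}
If $l(\Pi)=0$, then $\cO(N_X)$ is trivial on the tree $\Pi$, and the residues along its components $\Gamma_i$ are nonzero constants $\lambda_i$. The Camacho--Sad formula says that $\sum\lambda_i\Gamma_i$ is orthogonal to every $\Gamma_i$. This contradicts negative definiteness.
\end{proof}

\subsection{The surface $Y$}
Let $\pi\colon X\to Y$ be the contraction of $R$. The curve $D_Y=\pi(D)$ has smooth components, and its singular points are nodes and $c$ ordinary triple points. We have $\pi^*D_Y=D+2R$ and $G=\pi^*(2K_Y+D_Y)$, and
\begin{equation}\label{eq:onY}
D_Y\cdot(K_Y+D_Y)=2c-2,\qquad K_Y\cdot(K_Y+D_Y)=p-c .
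\end{equation}

Let $\cT$ be the sheaf of vector fields on $Y$ tangent to $D_Y$. Near a triple point $D_Y$ is given by a cubic form, and $\cT$ is freely generated by the Euler field and the Hamiltonian field of this form. Let $\cE$ be the dual bundle. It has determinant $K_Y+D_Y$. Lifting the two generators, we get an inclusion $\pi^*\cT\subset\cT_X(-\log D)$ with cokernel $\bigoplus\cO_{R_j}(-1)$. So the two bundles have the same Euler characteristic, and so do their determinants. It follows that $c_2(\cE)=c_2(\Omega^1_X(\log D))$. The latter is the Euler characteristic of $U$, which is $1$. By Riemann--Roch, for every divisor $M$ on $Y$,
\begin{equation}\label{eq:RR}
\chi(\cE(M))=\chi(M)+\chi(K_Y+D_Y+M)-1=M\cdot(M+D_Y)+c .
\end{equation}

On $Y$ a foliation corresponds to an exact sequence
\begin{equation}\label{eq:seq}
0\to\cO(N)\to\cE\to\mathcal I(L)\to0,\qquad N+L=K_Y+D_Y,
\end{equation}
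where $\mathcal I$ is an ideal sheaf of finite colength $w$. Equivalently, it is given by a section $\theta$ of $\cT(L)$ with isolated zeros. Let $o_j\ge0$ be the order of vanishing along $R_j$ of the lift of $\theta$ to $\cT_X(-\log D)(\pi^*L)$. Then
\begin{equation}\label{eq:lift}
L_X=\pi^*L-\sum o_jR_j,\qquad N_X=\pi^*N+\sum(o_j-1)R_j .
\end{equation}
Set $k=K_Y\cdot L$. From $c_2(\cE)=1$ and Riemann--Roch we obtain
\begin{equation}\label{eq:numerics}
N\cdot L=1-w,\qquad \chi(L)=\tfrac12(L\cdot D_Y+w+1),\qquad \chi(K_Y+L)=\chi(L)+k .
\end{equation}

The next lemma is a logarithmic variant of McQuillan's description of the negative part of $K_\cF$; compare \cite[Chapter 8]{Br1}.

\begin{lemma}\label{lem:nef}
We have $L=P+B$, where $P$ is nef and $B$ is supported on twigs of $D_Y$, with coefficients in $(0,1)$. Each component $\Gamma$ of $B$ satisfies $P\cdot\Gamma=N\cdot\Gamma=0$ and $K_Y\cdot\Gamma\ge0$.
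\end{lemma}
\begin{proof}
Let $\Gamma\subset D_Y$ be invariant, and let $b(\Gamma)$ be the number of singular points of $D_Y$ on it. The twisted vector field $\theta|_\Gamma$ is not zero and vanishes at these points, so $L\cdot\Gamma\ge b(\Gamma)-2$. Call $\Gamma$ \emph{simple} if equality holds. A \emph{string} is a maximal chain $\Gamma_1,\dots,\Gamma_s$ of simple components with $b(\Gamma_1)=1$ and $b(\Gamma_i)=2$ for $i>1$.

Let $y_i$ be the singular point of $D_Y$ on $\Gamma_i$ that does not lie on $\Gamma_{i-1}$. The eigenvalue of $\theta$ along $\Gamma_i$ at $y_i$ is not zero. Suppose that $y_1,\dots,y_{i-1}$ are nodes. Then $\Gamma_1+\dots+\Gamma_i$ lies over a cusp, so it is negative definite. By the Camacho--Sad formula and induction, the index of $\Gamma_i$ at $y_i$ is
\[-\disc(\Gamma_1+\dots+\Gamma_i)/\disc(\Gamma_1+\dots+\Gamma_{i-1})<0 .\]
At a triple point the linear part of $\theta$ is scalar and the index would be $1$. So every $y_i$ is a node at which the eigenvalues have negative ratio, and there are exactly two separatrices through it. It follows that the strings are disjoint twigs, and that no invariant curve outside $D_Y$ meets them. Their components satisfy $N\cdot\Gamma_i=0$ and $\Gamma_i^2\le-2$.

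Let $B$ be the divisor supported on the strings such that $P=L-B$ is orthogonal to their components. Its coefficient at $\Gamma_i$ is $\disc(\Gamma_{i+1}+\dots+\Gamma_s)/\disc(\Gamma_1+\dots+\Gamma_s)$. This lies in $(0,1)$, and it is at most $\frac12$ for $i=s$. Suppose that $P\cdot\Gamma<0$ for an irreducible curve $\Gamma$. After the strings are contracted, $\Gamma$ has negative self-intersection by Remark~\ref{rem:negdef}. The tangency formula on the contracted surface shows that $\Gamma$ is invariant.

If $\Gamma\not\subset D_Y$, then $L\cdot\Gamma=P\cdot\Gamma<0$. The lift of $\theta$ to the normalization of $\Gamma$ vanishes over all singular points of $\Gamma\cup D_Y$. So $\Gamma$ is rational and there is only one such point on the normalization. Then $\Gamma\cap U\cong\C$, contrary to (F1).

If $\Gamma\subset D_Y$ meets $t$ strings, then $t<b(\Gamma)$, because $D_Y$ has a triple point. We have $P\cdot\Gamma\ge L\cdot\Gamma-t/2$. This can be negative only if $\Gamma$ is simple and $(b(\Gamma),t)$ is $(1,0)$ or $(2,1)$. But then $\Gamma$ belongs to a string, a contradiction.
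\end{proof}

\begin{lemma}\label{lem:degree}
Suppose that $N\cdot H\ge0$. Then $L\cdot D_Y\ge1$. If equality holds, then $c=2$, every block not containing $C'$ has $\beta=l=1$, and, up to the order of the cusps, one of the following holds.
\begin{itemize}
\item[(i)] Neither $R_j$ is invariant, $o_1=o_2=0$ and $l(C')=1$.
\item[(ii)] $R_1$ is invariant and $R_2$ is not, $(o_1,o_2)=(1,0)$, and the block containing $C'$ has $\beta=1$ and $l=0$.
\end{itemize}
\end{lemma}
\begin{proof}
The curve $C'$ is invariant, since otherwise $\omega$ would give a nonzero section of $\Omega^1_{\CP^2}(-N\cdot H)$. Let $\Pi_0$ be its block, and let $i$ be the number of invariant curves $R_j$. For these curves $o_j=L_X\cdot R_j\ge1$, by \eqref{eq:Lblock}. By \eqref{eq:lift}, \eqref{eq:Lblock} and the tangency formula,
\[L\cdot D_Y=2\sum o_j+L_X\cdot D\ge2\sum o_j+\sum_\Pi\bigl(\beta(\Pi)-2+l(\Pi)\bigr),\]
where $\Pi$ runs over the blocks. The terms with $\Pi\ne\Pi_0$ are nonnegative by Lemma~\ref{lem:residue}, and $\beta(\Pi_0)\ge c-i$. Hence $L\cdot D_Y\ge c-2+i+l(\Pi_0)$. If $i=0$ and $c\le3$, then $\Pi_0=C'$ is negative definite, so $l(\Pi_0)\ge1$. This gives both the inequality and the description of the equality case.
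\end{proof}

\begin{lemma}\label{lem:noteff}
The class $2N-D_Y$ is not effective. The classes $N-L$ and $K_Y+L$ are not both effective.
\end{lemma}
\begin{proof}
By \eqref{eq:lift}, $N_X\ge\pi^*N-R$. If $2N-D_Y$ is effective, then so is $2N_X-D$. This contradicts (F4).

Suppose that $S\in|N-L|$ and $S'\in|K_Y+L|$. On $Y$ the curve $T_j$ is a $(-1)$--curve through the $j$-th triple point, and $(N+L)\cdot T_j\le1$, because $\beta(T_j)\le2$ on $X$. If neither $S$ nor $S'$ contained $T_j$, we would have $N\cdot T_j\ge L\cdot T_j\ge1$. So $S+S'$ passes through all the triple points. Now $3N\sim2S+S'+D_Y$, and the pull-back of the right hand side is at least $D+3R$. Hence $3N_X-D$ is effective, which again contradicts (F4).
\end{proof}

\subsection{Special foliations}
\begin{definition}
A foliation is \emph{special} if $mK_Y+N$ is effective for some integer $m\ge1$.
\end{definition}

Special foliations exist. Indeed, $\chi(\cE(K_Y))=p\ge1$ by \eqref{eq:onY} and \eqref{eq:RR}, and $H^2(\cE(K_Y))=0$ by (F2). The saturation of a section of $\cE(K_Y)$ is special with $m=1$. Every special foliation has $N\cdot H>0$, so Lemma~\ref{lem:degree} applies to it.

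\begin{lemma}\label{lem:key}
A special foliation has $k\ge-1$. If $k=-1$, then $m=1$, $w=0$, $(K_Y+N)\cdot P=0$ and $K_Y\cdot P=-1$.
\end{lemma}
\begin{proof}
By \eqref{eq:numerics} and Lemma~\ref{lem:nef},
\[mk+1=(mK_Y+N)\cdot P+mK_Y\cdot B+w,\]
and the three terms on the right are nonnegative.
\end{proof}

\begin{definition}\label{def:critical}
Suppose that $c=2$. Consider a foliation with $w=0$, $L\cdot D_Y=1$ and $N^2=0$, such that $K_Y+N$ is effective. We call it
\begin{itemize}
\item \emph{critical of the first kind} if $p=1$ and $k=-1$;
\item \emph{critical of the second kind} if $\cE\cong\cO(N)\oplus\cO(L)$ and $K_Y\cdot L=K_Y\cdot N=0$.
\end{itemize}
\end{definition}

We now come to the main result of this section.

\begin{theorem}\label{thm:critical}
If $c\ge2$ and $p\ge1$, then $c=2$ and there exists a critical foliation.
\end{theorem}
\begin{proof}
Fix an ample class on $Y$ on which $K_Y$ has negative degree. The degrees of invertible subsheaves of $\cE$ are bounded from above. Choose a special foliation for which the degree of $N$ is maximal. A section of $\cE(K_Y-N)$ would give a special foliation with conormal class at least $N-K_Y$, so there is none. By \eqref{eq:RR} and Serre duality,
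\begin{equation}\label{eq:step}
k+w+c-1=\chi(\cE(K_Y-N))\le\dim\Hom(\cE,\cO(N)).
\end{equation}
Note that $\chi(L)\ge1$ by \eqref{eq:numerics} and Lemma~\ref{lem:degree}. Also $H^2(L)=H^2(K_Y+L)=0$, because $L$ is pseudoeffective and not trivial.

Suppose that $N-L$ is effective. By Lemma~\ref{lem:noteff}, $\chi(L)+k=\chi(K_Y+L)\le0$. So $k=-1$ and $\chi(L)=1$. Thus $L\cdot D_Y=1$, and $c=2$ by Lemma~\ref{lem:degree}.

Suppose that $N-L$ is not effective. Then $\Hom(\cE,\cO(N))$ injects into the endomorphisms of $\cO(N)$. If it is zero, \eqref{eq:step} gives $k=-1$ and $c=2$. Otherwise $\cE\cong\cO(N)\oplus\cO(L)$ and $w=0$, and \eqref{eq:step} gives $k+c\le2$, so $c\le3$. The second summand defines a foliation $\cF'$ for which the roles of $N$ and $L$ are exchanged. Lemma~\ref{lem:degree} applies to $\cF'$, since $L\cdot H\ge0$. The numbers $L\cdot D_Y$ and $N\cdot D_Y$ are odd by \eqref{eq:numerics}, and their sum is $2c-2$. For $c=3$ both would be at least $3$, which is impossible. So $c=2$, $k\le0$ and $L\cdot D_Y=N\cdot D_Y=1$.

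We have shown that $c=2$, that $w=0$, and that either $k=-1$, or $k=0$ and \eqref{eq:seq} splits.

Next we claim that $L-N$ is not effective. If $L\sim N$, then the first case above gives $k=-1$ and $\chi(L)=1$, so $L^2=-1$, whereas $N\cdot L=1$. Hence a nonzero section of $\cO(L-N)$ vanishes on some irreducible curve $\Gamma$. As $H^1(\cO_Y)=0$, it lifts to a section $\omega_1$ of $\cE(-N)$. Along $\Gamma$ this lift is a constant multiple of the nowhere vanishing section that defines $\cF$. Subtracting this multiple, we get a special foliation with conormal class at least $N+\Gamma$. This contradicts maximality and proves the claim.

By Lemma~\ref{lem:noteff} we also have $h^2(L-N)=h^0(2N-D_Y)=0$. Therefore
\[0\ge\chi(L-N)=\chi(\cE(-N))-1=K_Y\cdot N=p-2-k .\]
If $k=-1$, this gives $p=1$. By Lemma~\ref{lem:key}, $K_Y+N$ is effective, so $\chi(L)\le h^0(L)\le h^0(G)=1$. Thus $L\cdot D_Y=1$.

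If $k=0$, then $p\le2$, and $K_Y+L$ is effective because $\chi(K_Y+L)=1$. For $p=1$ we replace $\cF$ by $\cF'$, which has $k=-1$. For $p=2$ we have $K_Y\cdot N=0$, and $K_Y+N$ is effective by symmetry.

In each case $\chi(L)=1$ gives $L^2=k$, and \eqref{eq:onY} gives $(N+L)^2=p$. So $N^2=p-2-k=0$, and the foliation is critical.
\end{proof}

\subsection{Critical foliations}
For a negative definite block $\Pi$ with $l(\Pi)=1$, let $\Pi^*$ be the $\Q$--divisor supported on $\Pi$ that has the same degree as $N_X$ on each component of $\Pi$. Put $\nu(\Pi)=-(\Pi^*)^2>0$. If $\Gamma$ is the component with $l(\Gamma)=1$, then $\nu(\Pi)$ is the coefficient of $\Gamma$ in $\Pi^*$, and
\begin{equation}\label{eq:nu}
\nu(\Pi)=\frac{\disc(\Pi-\Gamma)}{\disc\Pi}\ge\frac{1}{-\Gamma^2},
\end{equation}
with equality only if $\Pi=\Gamma$.

\begin{proposition}\label{prop:BB}
Let $\cF$ be critical.
\begin{itemize}
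\item[(a)] The form $\omega$ has no zeros on $X$, $\Dinv=D-R$, $L_X=\pi^*L$ and $N_X=\pi^*N-R$.
\item[(b)] Each of the five blocks $\Pi$ has $l(\Pi)=1$. It contains exactly one singular point $q(\Pi)$ of $\cF$ at which $D$ is smooth. This point lies on the component with $l=1$. It has exactly one separatrix outside $D$, and the index of this separatrix is $-\nu(\Pi)$.
\item[(c)] $\sum_\Pi\nu(\Pi)=2$.
\end{itemize}
\end{proposition}
\begin{proof}
We are in case (i) or (ii) of Lemma~\ref{lem:degree}. By \eqref{eq:lift}, $N_X\cdot L_X=1$. This equals $c_2(\Omega^1_X(\log D))$, so $\omega$ has no zeros. In particular two non-invariant components of $D$ do not meet. All blocks inside the $Q_j$ have $\beta=1$, and so does the block of $C'$ in case (ii). It follows that all components of $D-R$ are invariant.

Let $\Pi$ be a block with $l(\Pi)=1$. It is negative definite. Let $q$ be the zero of the residue, on a component $\Gamma$. Suppose that $q$ is a node of $D$. The residue along the other branch does not vanish at $q$, so that branch lies in $\Pi$. The part of $\Pi$ on that side of $q$ has $l=0$, which contradicts Lemma~\ref{lem:residue}. So $D$ is smooth at $q$. There $\omega=f_1\,dx/x+f_2\,dy$, where $f_2(q)\ne0$ and $f_1|_\Gamma$ has a simple zero. Hence $q$ is a nondegenerate singular point. The other singular points of $\cF$ are the nodes of $\Dinv$, and they are nondegenerate too.

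Let $\lambda_q$ be the index of $\Gamma$ at $q$. Trivialize $\cO(-N_X)$ on $\Pi\setminus\{q\}$ by a section vanishing at $q$. The residues along the components $\Gamma_i$ become nonzero constants $\lambda_i$, and we may assume that the residue along $\Gamma$ is $1$. The Camacho--Sad formula says that $\sum\lambda_i\Gamma_i=-\lambda_q\Pi^*$. Comparing the coefficients of $\Gamma$ we get $\lambda_q=-1/\nu(\Pi)$. As this is negative, there is exactly one other separatrix, of index $-\nu(\Pi)$.

By the Camacho--Sad formula, the right hand side of the Baum--Bott formula equals $\Dinv^2+2l(\Dinv)+\sum_q\lambda_q^{-1}$. The left hand side is $(\Dinv-N_X)^2=\Dinv^2+2l(\Dinv)+N_X^2$. Therefore $\sum\nu(\Pi)=-N_X^2$, where the sum is over the blocks with $l=1$.

In case (ii) we have $N_X^2=-1$, and the sum is over the two blocks in $Q_2$. Its two terms are positive and have coprime denominators, so it cannot equal $1$. Hence we are in case (i), where $N_X^2=-2$.
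\end{proof}

Put $\varepsilon_j=1-\nu(\Pi)-\nu(\Pi')$, where $\Pi$ and $\Pi'$ are the two blocks in $Q_j$. As $\nu(C')=1/\gamma$, part (c) reads
\begin{equation}\label{eq:eps}
\varepsilon_1+\varepsilon_2=1/\gamma .
\end{equation}
Fix a divisor $Z\in|K+N_X|=\pi^*|K_Y+N|$. It does not contain $C'$, because $Z\cdot H\le G\cdot H<d$. We have
\begin{equation}\label{eq:Z}
Z\cdot R_j=0,\qquad Z\cdot\Gamma=K\cdot\Gamma-l(\Gamma)\ \text{ for }\Gamma\subset\Dinv,\qquad \gamma=3+Z\cdot C' .
\end{equation}

\begin{theorem}\label{thm:first}
There is no critical foliation of the first kind.
\end{theorem}

\begin{theorem}\label{thm:second}
There is no critical foliation of the second kind.
\end{theorem}

\noindent These two theorems are proved in Sections~\ref{sec:first} and~\ref{sec:second}. They are needed only for $c=2$.

\section{Rational cuspidal curves}\label{sec:curves}
\subsection{The Negativity Conjecture}
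\begin{theorem}\label{thm:main}
Let $C\subset\CP^2$ be a rational cuspidal curve with at least two cusps. Then $\kappa(K_X+\frac12D)=-\infty$.
\end{theorem}
\begin{proof}
Since $K+D=(K+\frac12D)+\frac12D$ and $D$ is big, the statement is clear if $U$ is not of log general type. If it is, Theorems~\ref{thm:critical}, \ref{thm:first} and~\ref{thm:second} show that $p=0$, and Theorem~\ref{thm:equiv} applies.
\end{proof}

\subsection{The classification}
We combine Theorem~\ref{thm:main} with the following result.

\begin{theorem}[{\cite[Theorem 1.3]{PP1}, \cite[Theorem 1.2 and Proposition 5.3]{PP2}}]\label{thm:PP}
Let $C$ be a rational cuspidal curve with complement of log general type. Then $\kappa(K_X+\frac12D)=-\infty$ if and only if $C$ is of one of the following types, defined in \cite[Theorem 1.3]{PP1} and \cite[Definition 1.3]{PP2}:
\begin{itemize}
\item $\mathcal{OR}_1$, $\mathcal{OR}_2$, with one cusp;
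\item $\mathcal A,\dots,\mathcal J$, with two cusps;
\item $\mathcal{FZ}_1$, $\mathcal{FZ}_2$, $\mathcal{FE}$, $\mathcal Q_3$, $\mathcal Q_4$, with three or four cusps.
\end{itemize}
For all admissible values of the parameters, each type is realized by a curve which is unique up to projective equivalence. For these curves $H^i(\cT_X(-\log D))=0$ for all $i$.
\end{theorem}

The five types in the last item are the five rows of the table in the introduction. The complement of a curve with three or more cusps is of log general type \cite{Wak}. So Theorems~\ref{thm:main} and~\ref{thm:PP} give the next three statements.

\begin{theorem}\label{thm:three}
The rational cuspidal curves with at least three cusps are those in the table in the introduction. Each entry determines exactly one curve up to projective equivalence.
\end{theorem}

\begin{theorem}\label{thm:two}
The rational cuspidal curves with two cusps and complement of log general type are the curves of the ten types $\mathcal A,\dots,\mathcal J$ of \cite{PP1,PP2}.
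\end{theorem}

\begin{corollary}\label{cor:rigid}
If $C$ has at least two cusps and its complement is of log general type, then $H^i(\cT_X(-\log D))=0$ for all $i$.
\end{corollary}

\section{Examples and discussions}\label{sec:examples}
\subsection{Curves of degree $7$}
Let $f$ be the number of centers of the minimal log resolution that are not satellites. A direct computation gives $p=7+\gamma-c-f$, and Theorem~\ref{thm:main} implies that $p\le0$ if $c\ge2$.

In \cite[Section 5.2]{BH} four configurations on a curve of degree $7$ are left undecided by topological methods. In terms of Puiseux sequences they are
\[(4;6,15),(3;4);\qquad(3;14),(2;5);\qquad(3;13),(2;7);\qquad(3;10),(2;13).\]
They have $p=1,0,0,1$, respectively. So the first and the last do not occur. The third is the curve $\mathcal G(4)$ of \cite{PP1}.

\begin{remark}
The 2016 version of \cite{BH} reports the third configuration as obstructed and the last one as existing. These two entries appear to have been interchanged. The last one can be excluded independently of our theorem. The quadratic transformation centered at its three infinitely near triple points gives a quintic with a cusp $(2;13)$, and a line meeting it at two smooth points with multiplicities $3$ and $2$. This quintic is unique \cite[Theorem 2.3.10]{Nam}, and it is parametrized by $[1+2t^3:t^2+t^5:t^4]$. Neither point can be $t=\infty$. So $(t-t_1)^3(t-t_2)^2$, with $t_1t_2\ne0$, is a linear combination of the three coordinates. This requires $t_2=-\frac23t_1$, and then both $t_1^3=\frac35$ and $t_1^3=\frac58$.
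\end{remark}

\subsection{The conjecture of \cite{BN}}
Let $\delta=\frac12(d-1)(d-2)$. Write the product of the Alexander polynomials of the links of the cusps as $1+\delta(t-1)+(t-1)^2\sum_jq_jt^j$. The following inequality is \cite[Conjecture 2.1.4]{BN}. It compares the Seiberg--Witten invariant of the link of the superisolated singularity associated with $C$ to the geometric genus of that singularity.

\begin{corollary}\label{cor:BN}
Every rational cuspidal curve satisfies $\sum_{j=0}^{d-3}q_{jd}\le\frac16d(d-1)(d-2)$.
\end{corollary}
\begin{proof}
For at most two cusps this is deduced from \cite{BL} in \cite[Section 3]{BN}. It is verified in \cite[Section 4]{BN} for the known curves with more cusps. By Theorem~\ref{thm:three} there are no others.
\end{proof}

\subsection{The case of one cusp}\label{sec:onecusp}
For $c=1$ the inequality \eqref{eq:step} allows $k=0$ without a splitting of $\cE$. Moreover, some block may then have $l\ge2$, and the Baum--Bott formula no longer gives a relation like \eqref{eq:eps}. So in this case we obtain only Theorem~\ref{thm:equiv}.

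\section{Proof of Theorem~\ref{thm:first}}\label{sec:first}
This section is devoted to the following statement.

\begin{thmFirst}
There is no critical foliation of the first kind.
\end{thmFirst}

Suppose that $\cF$ is such a foliation. The proof has five steps. We denote the pull-backs of $P$ and $B$ to $X$ by the same letters, and we let $\zeta_j$ be the coefficient of $R_j$ in $Z$.

We choose the contraction $\psi$ of Section~\ref{sec:contract} as follows. For a given cusp, let $\mu_i$ be the multiplicity at $x_i$ of the reduced total transform of $C$. The exceptional curve of $x_i$ has $e=\mu_i-1$ when it is created. Let $r$ be the largest index with $\mu_r\ge4$, or $r=0$ if there is none. The \emph{first stage} of $\psi$ contracts, for both cusps, the exceptional curves of the $x_i$ with $i>r$. The remaining contractions form the \emph{second stage}. If $r\ge1$, the exceptional curve $W_j$ of $x_r$ is never contracted: it has $e\ge3$, and it ceases to be a $(-1)$--curve once a curve meeting it is contracted in the second stage.

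\subsection*{Step 1. The divisor $Z$ is contracted by $\psi$}
We claim that $G=P+(B+Z)$ is the Zariski decomposition. By Lemma~\ref{lem:key}, $P\cdot(B+Z)=0$ and $K\cdot P=-1$. If $P$ is big, the claim follows from the Hodge index theorem.

Suppose that $P^2=0$. Since $P$ is nef, the negative part of $G$ is at most $B+Z$, so $\psi^*G^+-P$ is pseudoeffective. Also $P\cdot\psi^*G^+\le P\cdot G=0$. Hence $\psi^*G^+$ is a nonzero multiple of $P$. By Proposition~\ref{prop:G}(c) the two classes are equal, and the claim follows.

Comparing integral and fractional parts with Proposition~\ref{prop:G}(a), we get $Z=Z_0$ and $B=\Bk\Delta$. A curve $\Gamma$ contracted by $\psi$ is orthogonal to $P$ and disjoint from $B$, so $L_X\cdot\Gamma=0$. In particular $C'$ is not contracted, and by \eqref{eq:Lblock} each contracted component of $\Dinv$ satisfies
\begin{equation}\label{eq:contracted}
(\beta(\Gamma),l(\Gamma))=(2,0)\quad\text{or}\quad(1,1).
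\end{equation}

\subsection*{Step 2. Contracted curves outside $D$}
Let $A\not\subset D$ be contracted by $\psi$. By Lemma~\ref{lem:contract} it is disjoint from all the curves contracted before it. So it is a $(-1)$--curve on $X$, and it meets $D$ at two smooth points lying on $\Dinv$. As $L_X\cdot A=0$, the tangency formula shows that $A$ is invariant. Hence the two points are $q(\Pi)$ and $q(\Pi')$ for two different blocks, and the Camacho--Sad formula gives
\begin{equation}\label{eq:A}
\nu(\Pi)+\nu(\Pi')=1 .
\end{equation}
Two such curves would be disjoint, so they would involve four blocks. This contradicts Proposition~\ref{prop:BB}(c). Thus there is at most one such curve.

Write $Z=Z'+Z''$, according to the two stages. The divisor $Z'$ is the sum of the total transforms of the exceptional curves of those $x_i$ for which $i>r$ and $\mu_i=2$. If the second stage is not empty, it starts with $A$. Each later curve passes through the image of $A$, since otherwise it could have been contracted in the first stage. So either $Z''=0$, or the support of $Z''$ is connected and contains $A$.

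Call the cusp $z_j$ \emph{plain} if $Z''$ is disjoint from $Q_j$. This is the case whenever $A$ is disjoint from $Q_j$.

\subsection*{Step 3. Plain cusps}
\begin{lemma}\label{lem:plain}
A plain cusp is one of the following.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|l|c|c|c|}\hline
Type & Cusp & $v_j$ & $\zeta_j$ & $\varepsilon_j$\\\hline
\textup{I} & $(2_b)$ & $4b+2$ & $3$ & $\frac2{2b+1}-\frac12$\\\hline
\textup{II} & $(3_a)$ & $9a+3$ & $1$ & $\frac1{9a+3}$\\\hline
\textup{III} & $(3_a,2)$ & $9a+6$ & $0$ & $\frac4{9a+6}$\\\hline
\textup{IV} & $(4_a,2_b)$, $b\ge2$ & $16a+4b+2$ & $1$ & $\frac12-\frac{a(2b+1)}{8a+2b+1}$\\\hline
\end{tabular}
\end{center}
\end{lemma}
\begin{proof}
If $r=0$, the cusp is $(2_b)$, $(3)$ or $(3,2)$. Let $r\ge1$, and let $s$ be the number of satellites among $x_1,\dots,x_r$. On the surface obtained after the first stage, let $\tau\ge m_r\ge2$ be the intersection number of the images of $C'$ and $Q_j$. On the image of $Q_j$ the canonical class has degree $s-1$, and the log canonical class has degree $\tau-2$. The cusp is plain, so
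\[L_X\cdot Q_j=(G-Z')\cdot Q_j=s+\tau-3 .\]
By \eqref{eq:Lblock} and Proposition~\ref{prop:BB} the left hand side is zero. Recall that $\mu_r\ge4$. If $(s,\tau)=(0,3)$, then $m_1=\dots=m_r=3$, and the cusp is of type II or III. If $(s,\tau)=(1,2)$, then $x_r$ is the satellite, $(m_1,\dots,m_r)=(4,\dots,4,2,2)$, and the cusp is of type IV.

The number $\zeta_j$ is the sum of the $m_i$ with $i>r$ and $\mu_i=2$. Formula \eqref{eq:Z}, with $Z=Z'$ near $Q_j$, locates the two components with $l=1$. For type I they are the two tips. For type II they are the tip of the block $[2,2]$ and the $(-4)$--curve. For type III they are the two $(-3)$--curves. For type IV they are $T_j$ and the exceptional curve of $x_a$. By \eqref{eq:nu} the pairs of values of $\nu$ are
\[\Bigl(\frac12,\frac{2b-1}{2b+1}\Bigr),\quad\Bigl(\frac23,\frac a{3a+1}\Bigr),\quad\Bigl(\frac13,\frac{2a}{3a+2}\Bigr),\quad\Bigl(\frac12,\frac{a(2b+1)}{8a+2b+1}\Bigr).\qedhere\]
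\end{proof}

\begin{lemma}\label{lem:AinZ}
We have $Z''\ne0$.
\end{lemma}
\begin{proof}
Otherwise both cusps are plain, and $\gamma=3+\zeta_1+\zeta_2$ by \eqref{eq:Z}. The number $\varepsilon_j$ decreases in $a$ and in $b$. Its values are as follows.
\begin{itemize}
\item Type I: $\frac16$, $-\frac1{10}$, or at most $-\frac3{14}$.
\item Type II: positive and at most $\frac1{12}$.
\item Type III: $\frac4{15}$, $\frac16$, or positive and at most $\frac4{33}$.
\item Type IV: $\frac3{26}$, $\frac1{30}$, $\frac1{42}$, $-\frac1{58}$, or at most $-\frac1{34}$.
\end{itemize}
We compare these with \eqref{eq:eps}. For the pairs (I,I), (I,II), (II,II), (II,IV) and (IV,IV) the required sums are $\frac19,\frac17,\frac15,\frac15,\frac15$, and they do not occur. For (I,IV) the second value would have to be $-\frac1{42}$ or at least $\frac{17}{70}$. For (III,IV) it would have to be $-\frac1{60}$, $\frac1{12}$ or at least $\frac{17}{132}$. None of these occurs either.

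For (I,III) the only solution is $(2,2),(3,2)$. For (II,III) it is $(3),(3,3,2)$. For (III,III) the equation is $(v_1-12)(v_2-12)=144$, with solutions $(24,24)$ and $(15,60)$. In these four cases $v_1+v_2-\gamma$ equals $19$, $32$, $45$ and $72$. None of these is a square, contrary to \eqref{eq:dsquare}.
\end{proof}

So the curve $A$ exists and is a component of $Z$. By \eqref{eq:A} and Proposition~\ref{prop:BB}(c), the values of $\nu$ on the three blocks disjoint from $A$ add up to $1$.

\subsection*{Step 4. The position of $A$}
\begin{lemma}\label{lem:samecusp}
The curve $A$ does not meet both blocks over one cusp.
\end{lemma}
\begin{proof}
Suppose that it meets the two blocks $\Pi,\Pi'$ in $Q_2$. By \eqref{eq:A}, the effective $\Q$--divisor $\Phi=A+\Pi^*+\Pi'^*$ is orthogonal to all its components. So $\Phi^2=0$, and the components of $D-R_2$ form a basis of $\Phi^\perp$. Therefore the intersection form on $C'+Q_1$ is degenerate. Its kernel is spanned by the part $\Phi'$ of the total transform of $C$ that is supported on $C'+Q_1$.

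The divisors $\Phi$ and $\Phi'$ are disjoint and their classes are proportional. So their supports are fibers of a fibration of $X$. A simply connected fiber is not multiple \cite[III.8]{BHPV}, and $C'$ has multiplicity $1$ in $\Phi'$. Hence $\Phi'$ is a fiber, and $R_2$ is a section. But $R_2$ meets the support of $\Phi$ in two points.
\end{proof}

\begin{lemma}\label{lem:half}
Suppose that $A$ meets $Q_j$, and let $\Pi_j$ be the block in $Q_j$ disjoint from $A$. Then $Z''$ is disjoint from $\Pi_j+R_j$, and one of the following holds:
\begin{itemize}
\item $\zeta_j=1$ and $\nu(\Pi_j)\ge\frac12$;
\item $\zeta_j=0$ and $\nu(\Pi_j)\ge\frac13$, with equality only if $\Pi_j=[3]$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $r\ge1$, since $A$ is disjoint from the curves of the first stage. Suppose that $R_j\subset Z''$. Then some step with $e=1$ produces a point whose preimage $\Theta\subset X$ contains both $A$ and $R_j$. The curve $\Theta$ contains neither $C'$ nor $W_j$. So it meets the rest of $D$ at the point $R_j\cap C'$, at a point of $Q_j$ between $R_j$ and $W_j$, and at a point outside $Q_j$, at or beyond the other end of $A$. The boundary therefore has at least three branches at the image of $\Theta$. This contradicts Lemma~\ref{lem:contract}. So $R_j\not\subset Z''$. As $Z''\cdot R_j=0$ and $Z''$ is connected, the first claim follows.

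For $i>r$ we have $\mu_i=2$ only if $m_i=1$ and $x_i$ is not a satellite. This happens for at most one $i$. If it does, then $\zeta_j=1$, and the exceptional curves of $x_i,\dots,x_{n-1}$ form a block of $(-2)$--curves. This block is contracted in the first stage, so it is $\Pi_j$. If it does not, then $Z$ is disjoint from $\Pi_j+R_j$, and by \eqref{eq:Z} the component of $\Pi_j$ with $l=1$ is a $(-3)$--curve. In both cases we conclude by \eqref{eq:nu}.
\end{proof}

Suppose that $A$ meets $C'$ and $Q_2$. Then $z_1$ is plain, and $\nu(\Pi_2)=\varepsilon_1\le\frac4{15}$ by Lemma~\ref{lem:plain}. This contradicts Lemma~\ref{lem:half}. So $A$ meets both $Q_1$ and $Q_2$, and
\[\frac1{3+\zeta_1+\zeta_2}+\nu(\Pi_1)+\nu(\Pi_2)=1 .\]
By Lemma~\ref{lem:half} this forces $\zeta_1=\zeta_2=0$ and $\Pi_1=\Pi_2=[3]$. In particular $Z=Z''$.

\subsection*{Step 5. Finishing the proof}
Consider one of the cusps. Since $\Pi_j=[3]$ and $r\ge1$, its multiplicity sequence ends with $3,2,1,1$, and $x_r$ is this point of multiplicity $3$. So $\Pi_j,R_j,T_j,W_j$ form a chain $[3,1,2,3]$, none of whose components lies in $Z$. By \eqref{eq:Z}, $Z\cdot W_j=1-l(W_j)$. If $l(W_j)=1$, then $A$ meets $W_j$, which contradicts $Z\cdot W_j=0$. So $Z\cdot W_j=1$, and exactly one component $J_1$ of $D$ meeting $W_j$ lies in $Z$, with coefficient $1$.

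The support of $Z$ is connected and contains $A$. By \eqref{eq:contracted}, the branch of $Q_j$ at $W_j$ that begins with $J_1$ is a chain $J_1,\dots,J_a$ contained in $Z$, and its tip $J_a$ meets $A$. There may be one more branch at $W_j$. It is disjoint from $Z$ and has $l=0$, so by \eqref{eq:Z} it consists of $(-2)$--curves. Let $t\ge0$ be their number. The curve $Q_j$ contracts to a smooth point, and $W_j$ becomes a $(-1)$--curve after the first stage. This is possible only if the extra branch is a twig and $J_1,\dots,J_a$ is the chain $[t+2,2,\dots,2]$.

Put $u_0=1$. Let $u_i-1$ be the coefficient of $J_i$ in $Z$, and let $u_{a+1}-2$ be the coefficient of $A$. Then \eqref{eq:Z} reads $u_{i-1}+u_{i+1}=-J_i^2\,u_i$ for $1\le i\le a$. As $u_1=2$, we get
\[u_i=2+(i-1)(2t+1),\qquad 1\le i\le a+1 .\]
Use primes for the other cusp, and order the cusps so that $t\le t'$. The equality $Z\cdot A=(G-L_X)\cdot A=0$ says that $u_{a+1}=u_a+u'_{a'}$. Hence
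\[2t+1=u'_{a'}=2+(a'-1)(2t'+1).\]
The right hand side is either equal to $2$ or greater than $2t+1$. This contradiction proves Theorem~\ref{thm:first}.\qed

\section{Proof of Theorem~\ref{thm:second}}\label{sec:second}
It remains to prove the following.

\begin{thmSecond}
There is no critical foliation of the second kind.
\end{thmSecond}

Suppose that $\cF$ is such a foliation, and let $\cF'$ be the foliation given by the summand $\cO(L)$. By \eqref{eq:onY} and \eqref{eq:numerics}, $N\cdot D_Y=1$, $L^2=0$ and $\chi(K_Y+L)=1$. So $\cF'$ is also critical of the second kind. We mark its invariants with a prime.

\subsection*{Step 1. The blocks are chains}
By Proposition~\ref{prop:BB}, $N_X+N'_X=K+D-R$. So if a component $\Gamma$ has $s$ neighbors in its block, then $l(\Gamma)+l'(\Gamma)=2-s$. Hence every block $\Pi$ is a chain, and the points $q(\Pi)$ and $q'(\Pi)$ lie on its two end components, one on each. For an end component the fraction in \eqref{eq:nu} is in lowest terms. Therefore $\varepsilon_j$ and $\varepsilon'_j$ have denominator exactly $v_j$.

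\subsection*{Step 2. One of the curves $T_j$ is a tip}
Suppose that $\beta(T_1)=\beta(T_2)=2$. We work on $Y$, where the $T_j$ are disjoint $(-1)$--curves. We have $L\cdot T_j=l(T_j)$ and $N\cdot T_j=l'(T_j)$, and these add up to $1$. So the class $S=N-L$ satisfies $S\cdot T_j=\pm1$. Moreover $\chi(\pm S)=0$, and $K_Y\pm S$ is not effective by Lemma~\ref{lem:noteff}. Hence $H^2(\pm S+M)=0$ for every effective $M$.

Suppose that the signs differ, say $S\cdot T_1=1$ and $S\cdot T_2=-1$. By Riemann--Roch, $S+T_1$ and $T_2-S$ are effective. The system $|T_1+T_2|$ has only one member, so $S\sim T_2-T_1$. Then $\pi^*S$ has degree $-1$ on the block in $Q_1$ that does not contain $T_1$. But $\pi^*S=N_X-N'_X$ has degree $0$ on every block.

Suppose that the signs agree. Exchanging the foliations if necessary, we may assume that $S\cdot T_j=1$, so $L\cdot T_j=0$. Then $h^0(S+T_1+T_2)\ge2$. The effective class $K_Y+L$ is negative on both $T_j$, so $K_Y+L-T_1-T_2$ is effective. Adding the two classes we get $h^0(K_Y+N)\ge2$. On the other hand, $N$ has degree $-1$ on the tip of the block containing $T_1$. So in the decomposition $N=P'+B'$ given by Lemma~\ref{lem:nef} for $\cF'$ we have $B'\ne0$ and $P'^2=-B'^2>0$. Kawamata--Viehweg vanishing gives $h^0(K_Y+N)=\chi(K_Y+N)=1$, a contradiction.

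We may therefore assume that $T_2$ is a tip. Let $\Pi$ be the other block in $Q_2$, and let $W$ be its component meeting $R_2$. Let $a\le b$ be the discriminants of the two sides of $W$ in the chain $\Pi$; an empty side has discriminant $1$. Contracting $R_2$ and $T_2$ raises $W^2$ by $2$ and turns $\Pi$ into a chain of discriminant $1$. So $a$ and $b$ are coprime, and
\[n=\disc\Pi=2ab+1,\qquad v_2=2n .\]
Let $s<t$ be the discriminants of the blocks in $Q_1$, so that $v_1=st$.

\subsection*{Step 3. We have $\gamma\ge6$}
By \eqref{eq:Z}, $Z\cdot T_2=-1$ and $Z\cdot R_2=0$. So $Z$ contains $T_2$ and hence $R_2$. Thus $\gamma\ge4$. Now we use \eqref{eq:eps}, Step 1 and $v_2\equiv2\bmod4$. If $\gamma=4$, then $4$ divides $v_1$, and \eqref{eq:dsquare} gives $d^2\equiv2\bmod4$. If $\gamma=5$, then $v_1\equiv2\bmod4$ and $d^2\equiv3\bmod4$. Both are impossible. In the same way we see that $v_1$ is odd if $\gamma=6$.

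\subsection*{Step 4. A quadratic relation}
Contract the five blocks. We obtain a surface $\ol X$ with cyclic quotient singularities and with $b_2(\ol X)=2$. Outside $\Dinv$ the forms $\omega$ and $\omega'$ are holomorphic, and $\omega\wedge\omega'$ does not vanish, because $N_X+N'_X=K+\Dinv$. So the orbifold cotangent bundle of $\ol X$ is the direct sum of two orbifold line bundles $\ol N$ and $\ol N{}'$, the images of $N_X$ and $N'_X$.

The Chern class of each summand lies in the corresponding summand of $H^1(\Omega^1)=H^1(\ol N)\oplus H^1(\ol N{}')$. This is \cite[Lemma 3.1]{Bea}. Its proof uses a canonical partial connection, so it applies to orbifolds as well. Thus both classes have square zero, and they are linearly independent unless one of them vanishes. In either case the image $\ol R$ of $R_2$ satisfies
\[(\ol N\cdot\ol N{}')\,\ol R{}^2=2(\ol N\cdot\ol R)(\ol N{}'\cdot\ol R).\]

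We compute these numbers. The pull-back of $\ol N$ to $X$ is $N_X$ minus the sum of the five divisors $\Pi^*$, and similarly for $\ol N{}'$. We have $N_X\cdot N'_X=-1$. By Step 1, each block adds the reciprocal of its discriminant to this product. Next, $N_X\cdot R_2=N'_X\cdot R_2=1$. The divisors $\Pi^*$ of the two foliations have coefficient $\frac1\gamma$ at $C'$, coefficient $\frac12$ at $T_2$, and coefficients $\frac an$ and $\frac bn$, in some order, at $W$. Finally, $\ol R{}^2=-1+\frac1\gamma+\frac12+\frac{ab}n$. So the relation becomes
\begin{equation}\label{eq:quad}
\eta\rho=2y_ay_b,
\end{equation}
where
\begin{align*}
\eta&=\frac1\gamma+\frac1n+\frac1s+\frac1t-\frac12,&\rho&=\frac1\gamma-\frac1{2n},\\
y_a&=\frac12-\frac1\gamma-\frac an,&y_b&=\frac12-\frac1\gamma-\frac bn .
\end{align*}

\subsection*{Step 5. Finishing the proof}
Suppose first that $a=1$. Then $y_b=-\rho$. If $\rho\ne0$, then \eqref{eq:quad} gives $\frac1s+\frac1t=\frac1\gamma+\frac1n-\frac12\le0$, which is absurd. Let $\rho=0$. The curve $W$ is an end of $\Pi$, so we may assume that $q(\Pi)\in W$. Then $\varepsilon_2=\frac12-\frac bn=\frac1\gamma$, and $\varepsilon_1=0$ by \eqref{eq:eps}. This contradicts Step 1.

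Hence $a\ge2$, $b\ge3$ and $n\ge13$. It follows that
\[\frac an\le\frac2{13},\qquad\frac bn\le\frac14-\frac1{4n}.\]
If $s=2$, then $T_1$ is a tip, and the same argument gives $t\ge13$. So in all cases $\frac1s+\frac1t\le\frac7{12}$.

Let $\gamma\ge7$. Then $y_a>\frac15$ and $y_b\ge\frac3{28}+\frac1{4n}$, so
\[2y_ay_b>\frac3{70}+\frac1{10n}.\]
If $\rho\le0$, then $\eta\rho<\frac1{52}$, because $\eta>-\frac12$ and $\rho>-\frac1{26}$. If $\rho>0$, then $\eta\rho<\frac17\bigl(\frac{19}{84}+\frac1n\bigr)$. As $n\ge13$, both bounds contradict \eqref{eq:quad}.

Let $\gamma=6$. By Step 3, $s$ and $t$ are odd. So $\frac1s+\frac1t\le\frac8{15}$ and $\eta\le\frac15+\frac1n$. We have $\rho=\frac{n-3}{6n}$ and $y_b\ge\frac{n+3}{12n}$, so \eqref{eq:quad} gives
\[y_a\le\frac{(n+5)(n-3)}{5n(n+3)}<\frac15 .\]
On the other hand $y_a>\frac13-\frac1{2b}$. Hence $b=3$, $a=2$ and $n=13$. Then $y_a=\frac7{39}$, while the upper bound is $\frac9{52}<\frac7{39}$. This contradiction proves Theorem~\ref{thm:second}.\qed

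\begin{thebibliography}{99}
\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.
\bibitem{Bea} A. Beauville, \emph{Complex manifolds with split tangent bundle}, in: Complex analysis and algebraic geometry, de Gruyter, 2000, 61--70.
\bibitem{BN} J. Bodn\'ar and A. N\'emethi, \emph{Lattice cohomology and rational cuspidal curves}, Math. Res. Lett. 23 (2016), 339--375.
\bibitem{BH} M. Borodzik and J. Hom, \emph{Involutive Heegaard Floer homology and rational cuspidal curves}, with an appendix by A. Schinzel, arXiv preprint, 2016.
\bibitem{BL} M. Borodzik and C. Livingston, \emph{Heegaard Floer homology and rational cuspidal curves}, Forum Math. Sigma 2 (2014), e28.
\bibitem{Br1} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.
\bibitem{Br2} M. Brunella, \emph{Foliations on complex projective surfaces}, in: Dynamical systems, Part II, Scuola Normale Superiore, Pisa, 2003, 49--77.
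\bibitem{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019), 1--49.
\bibitem{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem{Fen} T. Fenske, \emph{Rational cuspidal plane curves of type $(d,d-4)$ with $\chi(\Theta_V\langle D\rangle)\le0$}, Manuscripta Math. 98 (1999), 511--527.
\bibitem{FZ1} H. Flenner and M. Zaidenberg, \emph{$\Q$-acyclic surfaces and their deformations}, Contemp. Math. 162 (1994), 143--208.
\bibitem{FZ2} H. Flenner and M. Zaidenberg, \emph{On a class of rational cuspidal plane curves}, Manuscripta Math. 89 (1996), 439--459.
\bibitem{FZ3} H. Flenner and M. Zaidenberg, \emph{Rational cuspidal plane curves of type $(d,d-3)$}, Math. Nachr. 210 (2000), 93--110.
\bibitem{Iit} S. Iitaka, \emph{Algebraic geometry}, Graduate Texts in Mathematics 76, Springer, 1982.
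\bibitem{KP1} M. Koras and K. Palka, \emph{The Coolidge--Nagata conjecture}, Duke Math. J. 166 (2017), 3085--3145.
\bibitem{KP2} M. Koras and K. Palka, \emph{Complex planar curves homeomorphic to a line have at most four singular points}, J. Math. Pures Appl. 158 (2022), 144--182.
\bibitem{MT} M. Miyanishi and S. Tsunoda, \emph{Absence of the affine lines on the homology planes of general type}, J. Math. Kyoto Univ. 32 (1992), 443--450.
\bibitem{Nam} M. Namba, \emph{Geometry of projective algebraic curves}, Marcel Dekker, 1984.
\bibitem{Pal} K. Palka, \emph{Cuspidal curves, minimal models and Zaidenberg's finiteness conjecture}, J. Reine Angew. Math. 747 (2019), 147--174.
\bibitem{PP1} K. Palka and T. Pe\l ka, \emph{Classification of planar rational cuspidal curves. I. $\C^{**}$-fibrations}, Proc. London Math. Soc. 115 (2017), 638--692.
\bibitem{PP2} K. Palka and T. Pe\l ka, \emph{Classification of planar rational cuspidal curves. II. Log del Pezzo models}, Proc. London Math. Soc. 120 (2020), 642--703.
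\bibitem{Pio} J. Piontkowski, \emph{On the number of cusps of rational cuspidal plane curves}, Experiment. Math. 16 (2007), 251--255.
\bibitem{Wak} I. Wakabayashi, \emph{On the logarithmic Kodaira dimension of the complement of a curve in $P^2$}, Proc. Japan Acad. Ser. A 54 (1978), 157--162.
\end{thebibliography}
\end{document}
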